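\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title{Gaussian Optimal Transport in Banach Spaces}
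\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 2-Wasserstein distance between centered Gaussian measures on an arbitrary separable Banach space, for instance between Gaussian processes under the supremum norm. We show that jointly Gaussian couplings are optimal up to a constant factor if and only if the space has nontrivial type. Our main result is a nonlinear coupling theorem that holds in every space: the distance is at most a universal constant times the integral, over $\theta\in(0,1)$, of the Gaussian width of the set of functionals in the dual unit ball whose two variances have relative difference above $\theta$. We deduce a Karhunen--Lo\`eve theorem for all Banach spaces: a Gaussian element at mean-square distance $d$ from a $k$-dimensional subspace is at Wasserstein distance $O(d)$ from a Gaussian element of rank $O(k)$. We also bound the error caused by replacing a covariance by the sample covariance. In particular, Brownian motion can be coupled with a Gaussian process of rank $k$ with uniform error of the optimal order $k^{-1/2}$, which no series expansion achieves.
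\end{abstract}

\section{Introduction}
On a Hilbert space, quadratic optimal transport between Gaussian measures is a problem of linear algebra. The cost of a coupling depends only on its covariance, so a jointly Gaussian coupling is optimal, and the distance between $N(0,\m A)$ and $N(0,\m B)$ is the Procrustes distance between square roots of $\m A$ and $\m B$ \cite{DL,OP,Gelbrich,MPZ}. Yun and Zemel \cite{YZ} recently treated degenerate covariances in full generality, and showed that a linear optimal map always exists in at least one direction. Many questions about Gaussian processes, however, are posed in other norms. Confidence bands and extrema require uniform control of sample paths, as does the propagation of uncertainty through equations with random coefficients \cite{EPS}. Two difficulties then appear:
\begin{enumerate}
\item \textbf{Nonlinearity:} The cost of a coupling is no longer determined by its covariance. Replacing a coupling by the Gaussian one with the same covariance can increase the cost by an unbounded factor.
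\item \textbf{Comparison without coupling:} Inequalities of Sudakov--Fernique type \cite{Chatterjee} compare the suprema of two Gaussian processes through the variances of their increments. They do not put the two processes on one probability space with nearby paths.
\end{enumerate}

\subsection{Contribution}
Let $X$ and $Y$ be centered Gaussian elements of a separable Banach space $E$. We study
\[
 \W_p(X,Y):=\inf\big(\E\|X'-Y'\|^p\big)^{1/p},\qquad p=1,2,
\]
where the infimum runs over all couplings $(X',Y')$ of their laws. We write $\Lin_2(X,Y)$ for the same infimum, with $p=2$, over jointly Gaussian couplings only.

\paragraph{Extent of the Linear Theory}
We prove that $\Lin_2$ and $\W_2$ are equivalent on $E$ if and only if $E$ has nontrivial type, that is, does not contain the spaces $\ell_1^n$ uniformly (Theorem~\ref{thm:linear}). The Procrustes description of the distance thus survives, up to constants, in $L^p$ and in Sobolev spaces with $1<p<\infty$. It fails in $L^1[0,1]$ and in $C[0,1]$.

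\paragraph{A Coupling Theorem for Every Norm}
Let $K$ be the unit ball of $E^*$, let $\sigma_X^2(t)$ be the variance of $t(X)$, and let $X\oplus Y$ be the sum of independent copies of $X$ and $Y$. The functionals whose variance is distorted by more than $\theta$ form the set
\begin{equation}\label{eq:Ktheta}
 K_\theta:=\big\{t\in K:\ |\sigma_Y^2(t)-\sigma_X^2(t)|>\theta\,[\sigma_X^2(t)+\sigma_Y^2(t)]\big\}.
\end{equation}
Our main result (Theorem~\ref{thm:main}) states that, with a universal constant $C$,
\begin{equation}\label{eq:intro}
 \W_2(X,Y)\le C\int_0^1\Big(\E\sup_{t\in K_\theta}|t(X\oplus Y)|^2\Big)^{1/2}\rd\theta .
\end{equation}
A comparison of one-dimensional variances therefore produces a coupling of the entire elements. There is no assumption on the space or on the covariances. The inequality is false for $\Lin_2$, so the coupling has to be non-Gaussian in general. Its proof rests on a structure theorem for the mean Hessian of a function on Gauss space. We also give a lower bound on $\W_1$ in terms of the variances (Theorem~\ref{thm:lower}).

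\paragraph{Optimal Degenerate Approximation}
Consider the two approximation errors
\begin{equation}\label{eq:widths}
 d_k(X):=\inf_{\dim V\le k}\big(\E\dist(X,V)^2\big)^{1/2},\qquad
 a_k(X):=\inf_{\rk Y\le k}\W_2(X,Y),
\end{equation}
where $V$ is a subspace and $Y$ is Gaussian. The first is the average Kolmogorov width, and clearly $d_k\le a_k$. In a Hilbert space both equal the error of the truncated Karhunen--Lo\`eve expansion. In other spaces, truncated expansions can be worse than $d_k$ by an unbounded factor \cite{Maiorov,MW,KL}; see also \cite{LL,Creutzig}. We prove that nevertheless
\[
 a_{Ck}(X)\le C\,d_k(X)
\]
for every Gaussian element of every separable Banach space (Theorem~\ref{thm:rank}).

\paragraph{Application to Gaussian Processes}
Let $\hat X_n$ be Gaussian with the sample covariance of $n$ copies of $X$. Its Wasserstein error has been studied in Hilbert spaces, for instance in \cite{Minh}. We show that in every norm its mean is at most $Cn^{-1/2}\sum_{k\le n}d_k(X)/\sqrt{k+1}$ (Theorem~\ref{thm:sample}). For fractional Brownian motion of Hurst index $H$ under the supremum norm, we obtain the exact orders $a_k\asymp k^{-H}$ and, when $H\ne1/2$, $\E\W_2(X,\hat X_n)\asymp n^{-\min(H,1/2)}$. Jointly Gaussian couplings with a process of rank $k$ cannot do better than $k^{-H}\sqrt{\log k}$ \cite{KL}.

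\medskip
Section~\ref{sec:prelim} fixes notation and states the external results we use. Section~\ref{sec:linear} treats Gaussian couplings, and Section~\ref{sec:nonlinear} proves \eqref{eq:intro} and the lower bound. Section~\ref{sec:degenerate} concerns sample covariances and approximations of low rank, and Section~\ref{sec:processes} specializes to the supremum norm.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Throughout, $E$ is a separable real Banach space and all Gaussian elements are centered. The letters $c,C$ denote positive universal constants that may change between occurrences. We write $|\cdot|$ for a Euclidean norm, $g$ for a standard Gaussian vector, and $\|X\|_{L^2}:=(\E\|X\|^2)^{1/2}$. The \emph{rank} of a Gaussian element is the dimension of its support.

\begin{definition}[Width]
For a Gaussian element $X$, a set $L\subset K$ and $r>0$, put
\[
 w_X(L):=\Big\|\sup_{t\in L}|t(X)|\Big\|_{L^2},\qquad
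 K_X(r):=\{t\in K:\sigma_X(t)\le r\},\qquad \omega_X(r):=w_X(K_X(r)),
\]
with $w_X(\emptyset):=0$.
\end{definition}

\subsection{Green's Operators and Type}
A Gaussian element of rank at most $N$ has the law of $\m Gg$ for a linear map $\m G:\R^N\to E$, which we call a \emph{Green's operator}, following \cite{YZ}. A general Gaussian element is an $L^2$-convergent series $\sum_i g_ix_i$ with $x_i\in E$ and independent standard normal $g_i$ \cite{Bogachev}. For every seminorm $p$ on $\R^N$ and every matrix $\m R$ of operator norm at most one,
\begin{equation}\label{eq:contraction}
 \|p(\m Rg)\|_{L^2}\le\|p(g)\|_{L^2},
\end{equation}
because $\m R$ is an average of orthogonal matrices.

The \emph{K-convexity constant} $\kappa(E)$ is the least $\kappa\in[0,\infty]$ such that
\begin{equation}\label{eq:kappa}
 \Big\|\sum_{i=1}^N\xi_i\,\E[\xi_iD]\Big\|_{L^2}\le\kappa\|D\|_{L^2}
\end{equation}
whenever $\xi_1,\dots,\xi_N$ are independent standard normal variables and $D$ is a square integrable random element of $E$ on the same probability space. Pisier's theorem \cite{Pisier82}, \cite[Chapter 2]{PisierBook} states that $\kappa(E)<\infty$ if and only if $E$ has nontrivial type. Otherwise $E$ contains a $2$-isomorphic copy of every $\ell_1^n$.

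\subsection{External Results}
Besides standard Gaussian inequalities \cite{Bogachev} and It\^o calculus, we use the following facts.
\begin{enumerate}
\item[(F1)] \emph{Superposition} \cite[Theorem 8.2.1]{AGS}. Let a weakly continuous curve of probability measures $(\mu_s)_{s\in[0,b]}$ on $\R^N$ solve $\partial_s\mu_s+\mathrm{div}(v_s\mu_s)=0$, with $\iint|v_s|^2\rd\mu_s\rd s<\infty$. Then there is a random absolutely continuous path $\zeta$ with $\zeta_s\sim\mu_s$ for all $s$ and $\dot\zeta_s=v_s(\zeta_s)$ for almost all $s$.
\item[(F2)] \emph{Matrix deviation} \cite{Schechtman}, \cite[Theorem 1.4]{LMPV}. If $X_1,\dots,X_n$ are independent copies of a Gaussian element $X$ and $\hat\sigma^2(t):=n^{-1}\sum_it(X_i)^2$, then for every $L\subset K$
\[
 \Big\|\sup_{t\in L}|\hat\sigma(t)-\sigma_X(t)|\Big\|_{L^2}\le Cn^{-1/2}w_X(L).
\]
For finite $L$ this is the integrated form of the cited tail bound. The general case follows by separability.
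\item[(F3)] \emph{Ultrametric subsets} \cite{Tal87}, \cite[Section 1.1.1]{MN}. For a finite metric space, let $\gamma_2(T,\rho):=\inf_\pi\max_t\int_0^\infty\sqrt{\log(1/\pi(B_\rho(t,v)))}\rd v$, where $\pi$ ranges over probability measures on $T$. There exist $U\subset T$, an ultrametric $\rho'\le\rho$ on $U$ and a probability measure $\pi$ with support $U$ such that
\[
 \int_0^\infty\sqrt{\log(1/\pi(B_{\rho'}(t,v)))}\rd v\ge c\,\gamma_2(T,\rho)\qquad\text{for all }t\in U.
\]
\end{enumerate}

\section{Linear Transport}\label{sec:linear}
This section identifies the spaces in which Gaussian couplings lose only a constant factor.

\begin{theorem}[Linear Transport]\label{thm:linear}
Let $E$ be a separable Banach space.
\begin{enumerate}
\item If $E$ has nontrivial type, then all Gaussian elements $X,Y$ satisfy
\[
 \W_2(X,Y)\le\Lin_2(X,Y)\le2\kappa(E)\,\W_2(X,Y).
\]
If $\rk Y\le\rk X<\infty$, a linear map on the support of $X$ transports $X$ to $Y$ within this bound.
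\item Otherwise $\Lin_2/\W_2$ is unbounded, even over Gaussian elements of finite rank.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
\emph{Part 1.} Truncating the series of $X$ and $Y$ changes $\W_2$ by at most the $L^2$ norms of the remainders. Adding independent remainders to a Gaussian coupling of the truncations gives a Gaussian coupling of $X$ and $Y$. We may therefore assume $\rk Y\le\rk X=N<\infty$.

Take an optimal coupling and write it as $X=\m G\xi$, $Y=\m M\eta$. Here $\m G$ is injective, and $\xi,\eta$ are standard Gaussian in $\R^N$, not necessarily jointly; if $\rk Y<N$, we pad $\eta$ with independent coordinates. Let $\m R=\E[\eta\xi^\top]$ have polar decomposition $\m U\m P$, with $\m U$ orthogonal and $\m P\succeq\m0$. Apply \eqref{eq:kappa} to $D=X-Y$, once with $\xi$ and once with $\eta$. This shows that both
\[
 \|(\m G-\m M\m U\m P)g\|_{L^2}\quad\text{and}\quad
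 \|(\m G\m R^\top-\m M)g\|_{L^2}=\|(\m G\m P-\m M\m U)g\|_{L^2}
\]
are at most $\kappa(E)\W_2(X,Y)$. Now
\[
 (\m G-\m M\m U\m P)+(\m G\m P-\m M\m U)=(\m G-\m M\m U)(\m I+\m P),
\]
and $(\m I+\m P)^{-1}$ is a contraction. By \eqref{eq:contraction}, $\|(\m G-\m M\m U)g\|_{L^2}\le2\kappa(E)\W_2(X,Y)$. The required map is $\m M\m U\m G^{-1}$.

\emph{Part 2.} By Pisier's theorem, it suffices to show that the ratio is unbounded in $L^1(\{-1,1\}^k)\cong\ell_1^{2^k}$ as $k\to\infty$. We use Riesz products, the classical witnesses that $L^1$ is not K-convex. Let $\epsilon_1,\dots,\epsilon_k$ be the coordinate functions and let $V:=\{x:\int x\epsilon_i=0\text{ for all }i\}$, where integrals are averages over the cube. With $\lambda:=\max_{i\le k}|g_i|$, set
\[
 Y_0:=\sum_ig_i\epsilon_i,\qquad
 e:=\frac\lambda2\Big[\prod_i\Big(1+\frac{g_i\epsilon_i}\lambda\Big)-\prod_i\Big(1-\frac{g_i\epsilon_i}\lambda\Big)\Big],\qquad h:=Y_0-e.
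\]
Both products are nonnegative with integral one, so $\|e\|\le\lambda$. The random element $h$ lies in $V$, is symmetric, and has norm at most $C_k|g|$.

Let $\zeta$ be standard Gaussian for some Euclidean structure on $V$, independent of $g$. Put $X:=b\zeta$ and $Y:=b\zeta+Y_0$, with $b$ large. The $\chi^2$-divergence of $\zeta+h/b$ from $\zeta$ equals
\[
 \E\exp(\ip h{h'}/b^2)-1=O_k(b^{-4}),
\]
where $h'$ is an independent copy of $h$; the linear term vanishes by symmetry. Talagrand's inequality \cite{Tal96} bounds the squared Euclidean Wasserstein distance to $\zeta$ by twice the relative entropy, hence by twice this divergence. Thus $\W_2(b\zeta+h,b\zeta)=O_k(1/b)$. Since $Y=b\zeta+h+e$, for large $b$ we have $\W_2(X,Y)\le C\sqrt{\log2k}$.

In any Gaussian coupling, on the other hand, $D:=Y-X$ is Gaussian, and the variables $\xi_i:=\int D\epsilon_i=\int Y\epsilon_i$ are independent standard normal. By the Cauchy--Schwarz inequality at each point of the cube,
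\[
 k=\int\E\Big[D\sum_i\xi_i\epsilon_i\Big]\le\sqrt k\int(\E D^2)^{1/2}=\sqrt{\pi k/2}\ \E\|D\|.
\]
Hence $\Lin_2(X,Y)\ge\sqrt{2k/\pi}$.
\end{proof}

\section{Nonlinear Transport}\label{sec:nonlinear}

\begin{definition}[Distortion Integral]
For Gaussian elements $X,Y$ of $E$, with $K_\theta$ as in \eqref{eq:Ktheta}, put
\[
 \D(X,Y):=\int_0^1w_{X\oplus Y}(K_\theta)\rd\theta .
\]
\end{definition}

We shall bound $\W_2$ by $\D$ through a dual argument. Along a Gaussian interpolation, the mean of a test function changes at a rate given by its mean Hessian, paired with the difference of the covariances. We therefore begin by describing mean Hessians.

\subsection{Mean Hessians}
Fix a norm $\|\cdot\|_*$ on $\R^N$, and write $\|Z\|_{L^2_*}:=(\E\|Z\|_*^2)^{1/2}$. A \emph{field} is a bounded progressively measurable process $(\Gamma_u)_{u\in[0,1]}$ of symmetric $N\times N$ matrices, in the filtration of a standard Brownian motion $\beta$ in $\R^N$. Each field comes with its own Brownian motion. Put
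\[
 Z(\Gamma):=\int_0^1\Gamma_u\rd\beta_u,\qquad \m H(\Gamma):=\E\int_0^1\Gamma_u\rd u .
\]
By the It\^o isometry,
\begin{equation}\label{eq:ito}
 \E[Z(\Gamma)\beta_1^\top]=\m H(\Gamma),\qquad \E[Z(\Gamma)Z(\Gamma)^\top]=\E\int_0^1\Gamma_u^2\rd u .
\end{equation}
Martingale transforms are not uniformly bounded over all norms. The next lemma avoids this by changing the driving Brownian motion instead of the martingale.

\begin{lemma}\label{lem:multiplier}
Let $\Gamma$ be a field and let $\chi:\R\to[-1,1]$ be Borel, with $\m0\preceq\Gamma_u\chi(\Gamma_u)\preceq\Lambda\m I$. Then there is a field $\Gamma'$ with $\m0\preceq\Gamma'_u\preceq\Lambda\m I$ such that
\[
 \m H(\Gamma')=\E\int_0^1\Gamma_u\chi(\Gamma_u)\rd u,\qquad \|Z(\Gamma')\|_{L^2_*}\le\|Z(\Gamma)\|_{L^2_*}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:multiplier}]
Let $\tilde\beta$ be an independent Brownian motion. By L\'evy's characterization,
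\[
 \mathrm{d}\beta'_u:=\chi(\Gamma_u)\rd\beta_u+(\m I-\chi(\Gamma_u)^2)^{1/2}\rd\tilde\beta_u
\]
defines a standard Brownian motion. Let $\Gamma'_u$ be a progressively measurable version of $\E[\Gamma_u\chi(\Gamma_u)\mid\beta'_s,\ s\le u]$, regarded as a field for $\beta'$. It has the stated bounds and the stated mean. For every square integrable $\R^N$-valued process $a$ that is progressively measurable for $\beta'$,
\[
 \E\Big[Z(\Gamma)\int_0^1\ip{a_u}{\mathrm{d}\beta'_u}\Big]
 =\E\int_0^1\Gamma_u\chi(\Gamma_u)a_u\rd u
 =\E\int_0^1\Gamma'_ua_u\rd u
 =\E\Big[Z(\Gamma')\int_0^1\ip{a_u}{\mathrm{d}\beta'_u}\Big].
\]
Every centered square integrable function of $\beta'$ is such a stochastic integral. Hence $Z(\Gamma')=\E[Z(\Gamma)\mid\beta']$, and Jensen's inequality applies.
\end{proof}

\begin{proposition}[Structure of Mean Hessians]\label{prop:hessian}
Let $f\in C_c^\infty(\R^N)$. Then $\E\nabla^2f(g)$ is the difference of two matrices of the form
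\[
 \m H=\varepsilon\sum_{j=0}^\infty\E[Z_jZ_j^\top],\qquad\varepsilon>0,
\]
where each random vector $Z_j$ is defined jointly with a standard Gaussian vector $g_j$, and
\begin{equation}\label{eq:tail}
 \|Z_j\|_{L^2_*}\le2\|\nabla f(g)\|_{L^2_*},\qquad
 \varepsilon\sum_{i\ge j}\E|Z_i|^2=\E\ip{Z_j}{g_j}\qquad\text{for all }j\ge0.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:hessian}]
The field $\Gamma_u:=\E[\nabla^2f(\beta_1)\mid\beta_s,\ s\le u]$ satisfies
\[
 Z(\Gamma)=\nabla f(\beta_1)-\E\nabla f(\beta_1),\qquad\m H(\Gamma)=\E\nabla^2f(g),
\]
by It\^o's formula. Choose $\varepsilon>0$ such that the operator norm of $\nabla^2f$ never exceeds $1/\varepsilon$. Apply Lemma~\ref{lem:multiplier} with $\chi=1_{(0,\infty)}$ and with $\chi=-1_{(-\infty,0)}$. This gives fields $\Gamma^\pm$ with values between $\m0$ and $\m I/\varepsilon$ such that
\[
 \m H(\Gamma)=\m H(\Gamma^+)-\m H(\Gamma^-),\qquad\|Z(\Gamma^\pm)\|_{L^2_*}\le2\|\nabla f(g)\|_{L^2_*}.
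\]

Let $\Gamma^0$ be either of these fields. Obtain $\Gamma^{j+1}$ from $\Gamma^j$ by Lemma~\ref{lem:multiplier}, with $\chi(\lambda)=1-\varepsilon\lambda$ on $[0,1/\varepsilon]$. Put $Z_j:=Z(\Gamma^j)$ and $\m H_j:=\m H(\Gamma^j)\succeq\m0$, and let $g_j$ be the endpoint of the Brownian motion of $\Gamma^j$. The norms $\|Z_j\|_{L^2_*}$ do not increase, and \eqref{eq:ito} gives
\[
 \m H_j-\m H_{j+1}=\varepsilon\,\E[Z_jZ_j^\top],\qquad\tr\m H_j=\E\ip{Z_j}{g_j}.
\]
The first identity shows that $\sum_j\E|Z_j|^2<\infty$. The second then gives $\tr\m H_j\le(N\,\E|Z_j|^2)^{1/2}\to0$. Hence $\m H_j=\varepsilon\sum_{i\ge j}\E[Z_iZ_i^\top]$ for every $j$, which proves the claims.
\end{proof}

\subsection{Coupling Theorem}
We first work in a normalized finite-dimensional setting. Let $E=(\R^N,\|\cdot\|)$, with dual norm $\|\cdot\|_*$, and suppose that the covariances $\m A$ of $X$ and $\m B$ of $Y$ satisfy $\m A+\m B=\m I$. Then $X\oplus Y$ is a standard Gaussian vector $g$. Write
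\[
 \m S:=\m B-\m A,\quad q(t):=\ip{\m St}t,\quad K(r):=\{t\in K:|t|\le r\},\quad Q(r):=\max_{t\in K(r)}|q(t)|,\quad w:=w_g .
\]
Thus $Q(r)\le r^2$ and $K_\theta=\{t\in K:|q(t)|>\theta|t|^2\}$.

\begin{lemma}\label{lem:translate}
If $Q(r)>10\theta r^2$, then $w(K(r))\le16\,w(K_\theta)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:translate}]
Choose $t_0\in K(r)$ with $|q(t_0)|=Q(r)$, and let $u\in K(r)$. By polarization,
\[
 |\ip{\m St_0}u|=\big|q\big(\tfrac{t_0+u}2\big)-q\big(\tfrac{t_0-u}2\big)\big|\le2Q(r).
\]
The points $t_\pm:=t_0/2\pm u/16$ lie in $K(r)$, and
\[
 |q(t_\pm)|\ge\big(\tfrac14-\tfrac18-\tfrac1{256}\big)Q(r)>\theta r^2 .
\]
So $t_\pm\in K_\theta$. The claim follows from $u=8(t_+-t_-)$.
\end{proof}

\begin{proposition}\label{prop:dual}
In the normalized setting, every $f\in C_c^\infty(\R^N)$ satisfies
\[
 \big|\tr\big(\m S\,\E\nabla^2f(g)\big)\big|\le1280\sqrt2\;\D(X,Y)\,\|\nabla f(g)\|_{L^2_*}.
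\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:dual}]
By scaling, assume $\|\nabla f(g)\|_{L^2_*}=1/2$. Let $\m H$ be one of the two matrices of Proposition~\ref{prop:hessian}. It suffices to show $|\tr(\m S\m H)|\le320\sqrt2\,\D(X,Y)$.

Put $r_j^2:=\E|Z_j|^2$, and discard the indices with $r_j=0$. The variable $\nu_j:=\max(\|Z_j\|_*,|Z_j|/r_j)$ satisfies $Z_j\in\nu_jK(r_j)$ and $\E\nu_j^2\le2$. Together with \eqref{eq:tail}, this gives
\begin{equation}\label{eq:two}
 \E|q(Z_j)|\le2Q(r_j),\qquad
 \varepsilon\sum_{i\ge j}r_i^2=\E\ip{Z_j}{g_j}\le\sqrt2\,w(K(r_j)).
\end{equation}
Let $I_\theta:=\{j:Q(r_j)>10\theta r_j^2\}$. Since $Q(r_j)\le r_j^2$,
\[
 |\tr(\m S\m H)|\le2\varepsilon\sum_jQ(r_j)=20\int_0^1\varepsilon\sum_{j\in I_\theta}r_j^2\rd\theta .
\]
If $I_\theta$ is nonempty, apply the second part of \eqref{eq:two} and Lemma~\ref{lem:translate} to its least element. This bounds the integrand by $16\sqrt2\,w(K_\theta)$.
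\end{proof}

\begin{theorem}[Coupling Theorem]\label{thm:main}
For all Gaussian elements $X,Y$ of a separable Banach space,
\[
 \W_2(X,Y)\le3000\,\D(X,Y).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{(Step 1)} We start with the normalized setting. By Proposition~\ref{prop:dual} and the Hahn--Banach theorem, there is a Borel map $v:\R^N\to E$ with $\|v(g)\|_{L^2}\le1280\sqrt2\,\D(X,Y)$ and
\begin{equation}\label{eq:velocity}
 \E\ip{\nabla f(g)}{v(g)}=\E\tr(\m S\nabla^2f(g)),\qquad f\in C_c^\infty(\R^N).
\end{equation}
For $s\in[0,\pi/2]$, let $\mu_s:=N(0,\m A\cos^2s+\m B\sin^2s)$ and $c_s:=\min(\cos s,\sin s)$. The covariance of $\mu_s$ dominates $c_s^2\m I$. Hence $\mu_s$ is the law of $X_s:=c_sg+R_s$, with $R_s$ Gaussian and independent of $g$. For $0<s<\pi/2$, apply \eqref{eq:velocity} to $x\mapsto f(c_sx+R_s)$, conditionally on $R_s$. Combined with Gaussian interpolation, this yields
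\[
 \frac{\mathrm d}{\mathrm ds}\E f(X_s)=\sin s\cos s\ \E\tr(\m S\nabla^2f(X_s))
 =\frac{\sin s\cos s}{c_s}\,\E\ip{\nabla f(X_s)}{v(g)}.
\]
So $\mu_s$ solves the continuity equation with velocity a jointly measurable version of
\[
 v_s(x):=\max(\cos s,\sin s)\,\E[v(g)\mid X_s=x].
\]
By Jensen's inequality, $\|v_s(X_s)\|_{L^2}\le\|v(g)\|_{L^2}$. The endpoints of the path $\zeta$ in (F1) couple $X$ and $Y$, and
\[
 \|\zeta_{\pi/2}-\zeta_0\|_{L^2}\le\int_0^{\pi/2}\|v_s(X_s)\|_{L^2}\rd s\le640\sqrt2\,\pi\,\D(X,Y)\le3000\,\D(X,Y).
\]

\emph{(Step 2)} If $E$ is finite-dimensional, replace it by the support of $X\oplus Y$, which contains the supports of $X$ and $Y$. Functionals on this subspace extend to $E$ with the same norm, so $\D$ does not change. A choice of coordinates then gives $\m A+\m B=\m I$.

\emph{(Step 3)} In general, choose $t_1,t_2,\ldots\in K$ with $\|x\|=\sup_i|t_i(x)|$ for all $x\in E$, and let $\m P_N:=(t_1,\dots,t_N):E\to\ell_\infty^N$. The adjoint of $\m P_N$ maps the unit ball of $\ell_1^N$ into $K$, so $\D(\m P_NX,\m P_NY)\le\D(X,Y)$. By Step 2 and gluing, there are couplings $\pi_N$ of $X$ and $Y$ with
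\[
 \int\|\m P_M(x-y)\|^2\rd\pi_N(x,y)\le3000^2\,\D(X,Y)^2\qquad\text{for all }M\le N.
\]
These couplings are tight. Any weak limit point satisfies the same bound for every $M$, and we conclude by monotone convergence.
\end{proof}

\begin{remark}
Suppose that the variances of $X$ and $Y$ have relative difference at most $\theta$ outside a set $L\subset K$, in the sense that $K_\theta\subset L$. Then Theorem~\ref{thm:main} gives
\[
 \W_2(X,Y)\le C\big[\theta\,\|X\oplus Y\|_{L^2}+w_{X\oplus Y}(L)\big].
\]
The examples $Y=(1+\theta)X$ and $Y=0$ show that neither term can be omitted.
\end{remark}

\subsection{Lower Bound}
Conversely, a distortion of the variances forces a transport cost when it has the same sign on all increments of a set of functionals.

\begin{theorem}[Minoration]\label{thm:lower}
Let $T\subset K$ be finite, and let $\rho$ be a metric on $T$ such that
\[
 \sigma_Y(s-t)-\sigma_X(s-t)\ge\rho(s,t),\qquad s,t\in T.
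\]
Then $\W_1(X,Y)\ge c\,\gamma_2(T,\rho)$.
\end{theorem}

For $X=0$ this is the majorizing measure theorem \cite{Tal87}, whose geometric part (F3) we use. The function $F$ below is the dual form of Fernique's functional, the largest mean of a process at a random index with prescribed law; see \cite{Liu}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $U,\rho',\pi$ from (F3), and let $\Delta$ be the diameter of $(U,\rho')$. Testing with the $2$-Lipschitz functions $|(s-t)(\cdot)|$ gives $\Delta\le\sqrt{2\pi}\,\W_1(X,Y)$.

For $t\in U$, put $x_t:=t(X)+\varepsilon\xi_t$ and $y_t:=t(Y)+\varepsilon\xi_t$, with independent standard normal noise $\xi_t$. Choose $\varepsilon>0$ so small that $\|y_s-y_t\|_{L^2}-\|x_s-x_t\|_{L^2}\ge\rho'(s,t)/2$ for all $s,t$. Let $z^u$ be Gaussian with the nondegenerate covariance $(1-u)\Cov(x)+u\Cov(y)$, and define
\[
 \Phi(u,a):=\E\max_{t\in U}(z_t^u-a_t)+\sum_{t\in U}\pi(t)a_t,\qquad F(u):=\min_{a\in\R^U}\Phi(u,a).
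\]
The function $\Phi$ is smooth. It is unchanged when a constant is added to $a$, and it is coercive modulo constants, uniformly in $u\in[0,1]$. Hence $F$ is Lipschitz, and for almost every $u$ we have $F'(u)=\partial_u\Phi(u,a)$ at a minimizer $a$. Moreover $F(1)-F(0)\le\W_1(X,Y)$.

Write $z^u$ as an invertible linear image of a standard Gaussian vector, and let $C_t\subset\R^U$ be the polyhedron on which the maximum is attained at $t$. Minimality of $a$ means that $C_t$ has Gaussian measure $\pi(t)$. Let $\alpha_{st}$ be the Gaussian surface measure of $C_s\cap C_t$. The distributional Hessian of the maximum is carried by these faces, so Gaussian interpolation gives
\[
 \partial_u\Phi(u,a)=\frac12\sum_{\{s,t\}}\frac{\|y_s-y_t\|_{L^2}^2-\|x_s-x_t\|_{L^2}^2}{\|z_s^u-z_t^u\|_{L^2}}\,\alpha_{st}
 \ge\frac14\sum_{\{s,t\}}\rho'(s,t)\,\alpha_{st}.
\]
The closed $\rho'$-balls of radius $v$ form a partition $\mathcal P_v$ of $U$. With $\mathrm{Per}$ the Gaussian perimeter,
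\[
 \sum_{\{s,t\}}\rho'(s,t)\,\alpha_{st}=\frac12\int_0^\Delta\sum_{B\in\mathcal P_v}\mathrm{Per}\Big(\bigcup_{t\in B}C_t\Big)\rd v .
\]
By Gaussian isoperimetry, the perimeter is at least $c\,\pi(B)\sqrt{\log(1/\pi(B))}$ when $\pi(B)\le1/2$. At most one ball of $\mathcal P_v$ has larger mass, and for that ball $\pi(B)\sqrt{\log(1/\pi(B))}\le1$. Averaging (F3) over $t\sim\pi$, we obtain $F'(u)\ge c\gamma_2(T,\rho)-C\Delta$. It remains to integrate over $u$ and use the bound on $\Delta$.
\end{proof}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:lower} do not match for every pair of covariances. We leave open a two-sided formula for all pairs in spaces of trivial type. The next section shows that Theorem~\ref{thm:main} is strong enough to settle the problem of low-rank approximation in every space.
\end{remark}

\section{Degenerate Approximation}\label{sec:degenerate}

\subsection{Sample Covariance}
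Let $X_1,\dots,X_n$ be independent copies of $X$, and let $\hat X_n:=n^{-1/2}\sum_ig_iX_i$ with independent standard normal multipliers. Given the sample, $\hat X_n$ is Gaussian of rank at most $n$. The random variable $\W_2(X,\hat X_n)$ always refers to this conditional law.

\begin{proposition}\label{prop:sample}
Let $J:=\lfloor\log_4n\rfloor$, and let $b_{-1},b_0,\dots,b_J>0$ satisfy $\omega_X(2^{-j}b_j)\le b_j$. Then
\[
 \E\,\W_2(X,\hat X_n)\le\frac C{\sqrt n}\sum_{j=-1}^J2^jb_j .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:sample}]
Put $r_j:=2^{-j}b_j$ and $L_j:=K_X(r_j)$. We have $L_{-1}=K$, since otherwise some $t\in K$ has $\sigma_X(t)=2b_{-1}$, which forces $\omega_X(2b_{-1})\ge2b_{-1}$. Define the following functions of the sample:
\[
 \eta_j:=r_j^{-1}\sup_{t\in L_j}|\hat\sigma(t)-\sigma_X(t)|,\qquad w_j:=w_{X\oplus\hat X_n}(L_j).
\]
By (F2), $\|\eta_j\|_{L^2}\le C2^j/\sqrt n$. Given the multipliers $g=(g_1,\dots,g_n)$, the element $X\oplus\hat X_n$ has the law of $(1+|g|^2/n)^{1/2}X$. Hence $\E w_j^2=2\omega_X(r_j)^2\le2b_j^2$.

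If $t\in K\setminus L_j$, then $r_jt/\sigma_X(t)\in L_j$. So $|\hat\sigma(t)-\sigma_X(t)|\le\eta_j\sigma_X(t)$, and
\[
 |\hat\sigma^2(t)-\sigma_X^2(t)|\le2\eta_j\,[\hat\sigma^2(t)+\sigma_X^2(t)].
\]
Thus $K_\theta\subset L_j$ whenever $\theta\ge2\eta_j$. If this condition holds for all $0\le j\le J$, then $K_\theta\subset L_J$. Otherwise $K_\theta\subset L_{j-1}$, where $j\ge0$ is the first index at which it fails. Integrating over $\theta$ gives
\[
 \D(X,\hat X_n)\le w_J+2\sum_{j=0}^J\eta_jw_{j-1}.
\]
We conclude by Theorem~\ref{thm:main}, the Cauchy--Schwarz inequality and $2^J\ge\sqrt n/2$.
\end{proof}

\begin{theorem}[Sample Covariance]\label{thm:sample}
Let $X$ be a Gaussian element of a separable Banach space, and $\sigma:=\sup_{t\in K}\sigma_X(t)$. For all $n\ge1$,
\[
 \max\Big(d_n(X),\frac{c\,\sigma}{\sqrt n}\Big)\le\E\,\W_2(X,\hat X_n)\le\frac C{\sqrt n}\sum_{k=0}^n\frac{d_k(X)}{\sqrt{k+1}}.
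\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
We have $\W_2(X,\hat X_n)\ge d_n(X)$ because $\rk\hat X_n\le n$. For $t\in K$ we also have $\W_2(X,\hat X_n)\ge|\hat\sigma(t)-\sigma_X(t)|$, which has mean at least $c\sigma_X(t)/\sqrt n$.

For the upper bound, let $C_0$ be the constant of Lemma~\ref{lem:widths}, and put $k_j:=\lfloor4^j/(4C_0^2)\rfloor$. By that lemma, any $b_j>2C_0d_{k_j}(X)$ is admissible in Proposition~\ref{prop:sample}. Now $2^j\le C\sqrt{k_j+1}$ and $k_{j+1}\ge4k_j$, and only boundedly many $k_j$ vanish. Since $d_k$ is nonincreasing, $\sum_{j\le J}2^jd_{k_j}\le C\sum_{k\le n}d_k/\sqrt{k+1}$.
\end{proof}

\subsection{Optimal Rank Reduction}
Recall $d_k$ and $a_k$ from \eqref{eq:widths}. For applications it is convenient to include the small ball radius
\[
 \lambda_k(X):=\inf\{\lambda>0:\PP(\|X\|\le\lambda)\ge e^{-k}\}.
\]

\begin{theorem}[Karhunen--Lo\`eve in Wasserstein Distance]\label{thm:rank}
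There is a universal integer $C$ such that every Gaussian element $X$ of a separable Banach space satisfies, for all $k\ge1$,
\[
 d_{Ck}(X)\le a_{Ck}(X)\le C\min\big(d_k(X),\lambda_k(X)\big).
\]
\end{theorem}

We keep a part of $X$ of rank $O(k)$ and replace the covariance of the rest by a sample covariance. The part to be kept is chosen by a fixed point argument. This step, and the use of the Ornstein--Uhlenbeck semigroup to isolate the linear part of a map, are modelled on Pisier's work on regular ellipsoids and K-convexity \cite[Chapters 2 and 7]{PisierBook}.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
The first inequality is immediate. Fix $d>\min(d_k(X),\lambda_k(X))$.

\emph{(Step 1)} Truncate the series of $X$ to obtain $\m Gg$, with $g\in\R^N$ and $\|X-\m Gg\|_{L^2}\le d$. For matrices $\m0\preceq\m T\preceq\m I$, put $X_{\m T}:=\m G\m Tg$. In law, $X$ is the sum of $X_{\m T}$ and an independent Gaussian element. The inequalities of Jensen and Anderson therefore give $d_k(X_{\m T})\le d_k(X)$ and $\lambda_k(X_{\m T})\le\lambda_k(X)$. Set
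\[
 n:=4C_0^2k,\qquad\delta:=2C_0d,\qquad r_0:=\delta/\sqrt n=d/\sqrt k .
\]
By Lemma~\ref{lem:widths}, $\omega_{X_{\m T}}(r_0)\le\delta$ for every $\m T$.

The support function of the intersection of a compact convex symmetric set with a ball is the infimal convolution of their support functions. Hence, for $r>0$ and $x\in\R^N$,
\begin{equation}\label{eq:infconv}
 p_r(x):=\sup_{t\in K_{X_{\m T}}(r)}|t(\m G\m Tx)|=\min_{e+h=x}\big(\|\m G\m Te\|+r|h|\big),
\end{equation}
and $\|p_r(g)\|_{L^2}=\omega_{X_{\m T}}(r)$.

\emph{(Step 2)} Let $x=e_{\m T}(x)+h_{\m T}(x)$ be the unique decomposition that minimizes $\|\m G\m Te\|^2+r_0^2|h|^2$. By \eqref{eq:infconv} the minimum is at most $p_{r_0}(x)^2$, so
\begin{equation}\label{eq:eh}
 \|\m G\m Te_{\m T}(g)\|_{L^2}\le\delta,\qquad\E|h_{\m T}(g)|^2\le n.
\end{equation}
The map $h_{\m T}$ is odd, and it is the $1$-Lipschitz gradient of a convex function, namely a Moreau envelope. Its values are orthogonal to $\ker\m T$. By uniqueness of the minimizer, $h_{\m T}(x)$ is continuous in $\m T$. Consequently
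\[
 \m J(\m T):=\E[h_{\m T}(g)g^\top]=\E\nabla h_{\m T}(g)
\]
is symmetric and positive semidefinite, vanishes on $\ker\m T$, and is continuous in $\m T$. Bessel's inequality and \eqref{eq:eh} give $\tr[\m J(\m T)^2]\le n$.

\emph{(Step 3)} Let $\psi(s):=\min(1,\max(0,s))$. By Brouwer's theorem, some $\m0\preceq\m T\preceq\m I$ satisfies
\[
 \m T=\psi\big(\m T+\tfrac12\m I-\m J(\m T)\big).
\]
Fix this $\m T$ and write $\m J:=\m J(\m T)$. As a function of $\m T+\frac12\m I-\m J$, the matrix $\m T$ commutes with it, and hence with $\m J$. On a common eigenvector, with eigenvalues $\tau$ for $\m T$ and $\iota$ for $\m J$, we have $\tau=\psi(\tau+\frac12-\iota)$. The case $\tau=0$ is impossible, because it implies $\iota=0$. If $0<\tau<1$ then $\iota=\frac12$, and if $\tau=1$ then $\iota\le\frac12$. Therefore
\begin{equation}\label{eq:position}
 \m J\preceq\tfrac12\m I,\qquad\rk(\m I-\m T)\le4\tr(\m J^2)\le4n.
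\end{equation}

\emph{(Step 4)} For $0<\rho\le1$, let $P_\rho F(x):=\E F(\rho x+\sqrt{1-\rho^2}\,g)$. This operator is a contraction on $L^2$ with values in any normed space, and it multiplies Hermite polynomials of degree $i$ by $\rho^i$. The map $\tilde h(x):=h_{\m T}(x)-\m Jx$ is odd and has no linear part, so $\E|P_\rho\tilde h(g)|^2\le\rho^6n$. Applying $\rho^{-1}P_\rho$ to the identity $(\m I-\m J)x=e_{\m T}(x)+\tilde h(x)$ gives
\[
 (\m I-\m J)x=\rho^{-1}P_\rho e_{\m T}(x)+\rho^{-1}P_\rho\tilde h(x).
\]
By \eqref{eq:infconv} and \eqref{eq:eh}, $\|p_r((\m I-\m J)g)\|_{L^2}\le\delta/\rho+\rho^2r\sqrt n$. The matrix $\frac12(\m I-\m J)^{-1}$ is a contraction by \eqref{eq:position}, so \eqref{eq:contraction} yields
\begin{equation}\label{eq:regular}
 \omega_{X_{\m T}}(r)\le2\delta/\rho+2\rho^2r\sqrt n,\qquad r>0,\quad0<\rho\le1.
\end{equation}

\emph{(Step 5)} For $-1\le j\le\log_4n$, put $\rho_j:=\frac12(2^j/\sqrt n)^{1/2}$ and $b_j:=4\delta/\rho_j$. Then \eqref{eq:regular} gives $\omega_{X_{\m T}}(2^{-j}b_j)\le b_j$. By Proposition~\ref{prop:sample}, some realization of the sample produces a Gaussian element $Y'$ of rank at most $n$ with
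\[
 \W_2(X_{\m T},Y')\le C\delta\sum_{j\le\log_4n}(2^j/\sqrt n)^{1/2}\le C\delta .
\]
Finally, $\m Gg$ has the law of $X_{\m T}\oplus Y''$, where $Y'':=\m G(\m I-\m T^2)^{1/2}g$ has rank at most $4n$ by \eqref{eq:position}. The Gaussian element $Y:=Y'\oplus Y''$ has rank at most $5n$, and $\W_2(X,Y)\le d+C\delta\le Cd$.
\end{proof}

\section{Gaussian Processes}\label{sec:processes}
We now specialize to the supremum norm. To compare with the linear theory, note that when $(X,Y)$ is jointly Gaussian, $X-\E[X\mid Y]$ is independent of $Y$. Hence
\begin{equation}\label{eq:gausscoupling}
 \|X-Y\|_{L^2}\ge\|X-\E[X\mid Y]\|_{L^2}.
\end{equation}
If $\rk Y\le k$, the right-hand side is the error of a series expansion of $X$ truncated after $k$ terms.

Our first application is an analogue for couplings of Spencer's theorem on discrepancy \cite{Spencer}: it removes the factor $\sqrt{\log N}$ that a union bound would give.

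\begin{corollary}\label{cor:cube}
Let $N\ge2$, and let $X$ be a Gaussian element of $\ell_\infty^N$ whose coordinates have variance at most one. Then, for $1\le k\le N$ and $n\ge1$,
\[
 a_k(X)\le C\sqrt{\log(2N/k)},\qquad\E\,\W_2(X,\hat X_n)\le C\sqrt{N/n}.
\]
Moreover, the supremum of $\Lin_2/\W_2$ over pairs of Gaussian elements of $\ell_\infty^N$ is of order $\sqrt{\log N}$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
By \v Sid\'ak's inequality, $\PP(\|X\|\le\lambda)\ge(1-e^{-\lambda^2/2})^N$, so $\lambda_k(X)\le\sqrt{2\log(2N/k)}$. Also $\|X\|_{L^2}\le C\sqrt{\log N}$, which covers bounded $k$. Theorem~\ref{thm:rank} gives the first bound. Since $d_k\le a_k$, and $d_k=0$ for $k\ge N$, Theorem~\ref{thm:sample} gives the second.

The projection in \eqref{eq:kappa} does not increase the second moment of any coordinate, so $\kappa(\ell_\infty^N)\le C\sqrt{\log N}$. By Theorem~\ref{thm:linear}, this bounds the ratio from above. For the lower bound, let $X=g$ be standard. There is a Gaussian $Y$ of rank at most $N/2$ with $\W_2(g,Y)\le C$. In any Gaussian coupling, the covariance of $g-\E[g\mid Y]$ dominates an orthogonal projection $\m P$ of rank at least $N/2$. Let $Z$ be the signed basis vector with $\ip Zg=\|g\|_\infty$. By symmetry $\E[Zg^\top]=N^{-1}\E\|g\|_\infty\,\m I$, so \eqref{eq:gausscoupling} gives
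\[
 \Lin_2(g,Y)\ge\E\|\m Pg\|_\infty\ge\E\ip Z{\m Pg}\ge\tfrac12\E\|g\|_\infty\ge c\sqrt{\log N}.\qedhere
\]
\end{proof}

The last estimate holds for every Gaussian $Y$ of rank at most $N/2$. The proof of Proposition~\ref{prop:sample} bounds $\E\D(X,\hat X_n)$ itself, so taking $n=\lfloor N/2\rfloor$ gives such a $Y$ with $\D(g,Y)\le C$. Hence Theorem~\ref{thm:main} fails for Gaussian couplings.

\begin{corollary}\label{cor:process}
Let $X$ be a Gaussian element of $C[0,1]$ and let $\alpha>0$. Assume that $-\log\PP(\|X\|_\infty\le\varepsilon)=O(\varepsilon^{-1/\alpha})$ as $\varepsilon\to0$, and that the $j$-th eigenvalue of its covariance on $L^2[0,1]$ is at least a constant times $j^{-2\alpha-1}$. Then, with constants depending on $X$,
\[
 a_k(X)\asymp k^{-\alpha},\qquad\text{and}\qquad\E\,\W_2(X,\hat X_n)\asymp n^{-\min(\alpha,1/2)}\quad\text{if }\alpha\ne1/2 .
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:process}]
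The first assumption gives $\lambda_k=O(k^{-\alpha})$, so $d_k\le a_k=O(k^{-\alpha})$ by Theorem~\ref{thm:rank}. The supremum norm dominates the $L^2[0,1]$ norm, so $d_k^2$ is at least the sum of the eigenvalues after the $k$-th. Hence $d_k\asymp a_k\asymp k^{-\alpha}$, and Theorem~\ref{thm:sample} gives the second claim.
\end{proof}

For $\alpha=1/2$, Theorem~\ref{thm:sample} places the sampling error between the orders $n^{-1/2}$ and $n^{-1/2}\log n$. We do not determine its exact order.

\begin{example}[Fractional Brownian Motion]
Fractional Brownian motion of Hurst index $H\in(0,1)$ satisfies the assumptions with $\alpha=H$ \cite{MR,Bronski}. It can therefore be coupled with a Gaussian process of rank $k$ with uniform error of order $k^{-H}$, and this order is optimal. Every series expansion truncated after $k$ terms has error at least of order $k^{-H}\sqrt{\log k}$ \cite{KL}; for Brownian motion see \cite{MW}. By \eqref{eq:gausscoupling}, so does every Gaussian coupling. When $H<1/2$, the sample covariance of $k$ paths already attains the optimal order.
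\end{example}

\begin{example}[Integrated Brownian Motion]
Brownian motion integrated $m\ge1$ times satisfies the assumptions with $\alpha=m+1/2$ \cite{CL,GHT}. Under the supremum norm it thus has $a_k\asymp k^{-m-1/2}$, and its law is estimated at the parametric rate $\E\W_2(X,\hat X_n)\asymp n^{-1/2}$.
\end{example}

\begin{thebibliography}{99}
\small
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed. Birkh\"auser, 2008.
\bibitem{Bogachev} V. I. Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem{Bronski} J. C. Bronski. Small ball constants and tight eigenvalue asymptotics for fractional Brownian motions. \emph{J. Theoret. Probab.} 16 (2003).
\bibitem{Chatterjee} S. Chatterjee. An error bound in the Sudakov--Fernique inequality. arXiv:math/0510424, 2005.
\bibitem{CL} X. Chen and W. V. Li. Quadratic functionals and small ball probabilities for the $m$-fold integrated Brownian motion. \emph{Ann. Probab.} 31 (2003).
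\bibitem{Creutzig} J. Creutzig. Relations between classical, average, and probabilistic Kolmogorov widths. \emph{J. Complexity} 18 (2002).
\bibitem{DL} D. C. Dowson and B. V. Landau. The Fr\'echet distance between multivariate normal distributions. \emph{J. Multivariate Anal.} 12 (1982).
\bibitem{EPS} O. G. Ernst, A. Pichler and B. Sprungk. Wasserstein sensitivity of risk and uncertainty propagation. arXiv:2003.03129.
\bibitem{GHT} F. Gao, J. Hannig and F. Torcaso. Integrated Brownian motions and exact $L_2$-small balls. \emph{Ann. Probab.} 31 (2003).
\bibitem{Gelbrich} M. Gelbrich. On a formula for the $L^2$ Wasserstein metric between measures on Euclidean and Hilbert spaces. \emph{Math. Nachr.} 147 (1990).
\bibitem{KL} T. K\"uhn and W. Linde. Optimal series representation of fractional Brownian sheets. \emph{Bernoulli} 8 (2002).
\bibitem{LL} W. V. Li and W. Linde. Approximation, metric entropy and small ball estimates for Gaussian measures. \emph{Ann. Probab.} 27 (1999).
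\bibitem{LMPV} C. Liaw, A. Mehrabian, Y. Plan and R. Vershynin. A simple tool for bounding the deviation of random matrices on geometric sets. In \emph{Geometric Aspects of Functional Analysis}, Springer, 2017. arXiv:1603.00897.
\bibitem{Liu} J. Liu. Simple and sharp generalization bounds via lifting. arXiv preprint, 2025.
\bibitem{Maiorov} V. E. Maiorov. Average $n$-widths of the Wiener space in the $L_\infty$-norm. \emph{J. Complexity} 9 (1993).
\bibitem{MW} V. E. Maiorov and G. W. Wasilkowski. Probabilistic and average linear widths in $L_\infty$-norm with respect to $r$-fold Wiener measure. \emph{J. Approx. Theory} 84 (1996).
\bibitem{MPZ} V. Masarotto, V. M. Panaretos and Y. Zemel. Procrustes metrics on covariance operators and optimal transportation of Gaussian processes. \emph{Sankhya A} 81 (2019).
\bibitem{MN} M. Mendel and A. Naor. Ultrametric skeletons. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013). arXiv:1112.3416.
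\bibitem{Minh} H. Q. Minh. Finite sample approximations of exact and entropic Wasserstein distances between covariance operators and Gaussian processes. arXiv:2104.12368.
\bibitem{MR} D. Monrad and H. Rootz\'en. Small values of Gaussian processes and functional laws of the iterated logarithm. \emph{Probab. Theory Related Fields} 101 (1995).
\bibitem{OP} I. Olkin and F. Pukelsheim. The distance between two random vectors with given dispersion matrices. \emph{Linear Algebra Appl.} 48 (1982).
\bibitem{Pisier82} G. Pisier. Holomorphic semi-groups and the geometry of Banach spaces. \emph{Ann. of Math.} 115 (1982).
\bibitem{PisierBook} G. Pisier. \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press, 1989.
\bibitem{Schechtman} G. Schechtman. Two observations regarding embedding subsets of Euclidean spaces in normed spaces. \emph{Adv. Math.} 200 (2006).
\bibitem{Spencer} J. Spencer. Six standard deviations suffice. \emph{Trans. Amer. Math. Soc.} 289 (1985).
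\bibitem{Tal87} M. Talagrand. Regularity of Gaussian processes. \emph{Acta Math.} 159 (1987).
\bibitem{Tal96} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6 (1996).
\bibitem{YZ} H. Yun and Y. Zemel. Gaussian optimal transport beyond Brenier's theorem. arXiv preprint, December 2025.
\end{thebibliography}

\appendix
\section{Additional Results}
The following estimates use standard covering and concentration arguments.

\begin{lemma}\label{lem:widths}
There is a universal integer $C_0$ such that, for every Gaussian element $X$ and all $r>0$,
\[
 \omega_X(r)\le C_0\big(d_k(X)+r\sqrt k\big)\quad(k\ge0),\qquad
 \omega_X(r)\le C_0\big(\lambda_k(X)+r\sqrt k\big)\quad(k\ge1).
\]
\end{lemma}

\begin{proof}
The case $k=0$ is trivial, so let $k\ge1$. Put $L:=K_X(r)$ and $F:=\sup_{t\in L}|t(X)|$.

Let $\dim V\le k$, and let $\m R:E^*\to V^*$ be the restriction map. The set $\m RL$ is bounded, convex and symmetric. A volume comparison gives at most $5^k$ points $t_i\in L$ such that the sets $\m Rt_i+\frac12\m RL$ cover $\m RL$. Every $t\in L$ can then be written as $t_i+\frac12t'+t''$, where $t'\in L$, and $t''$ vanishes on $V$ and has norm at most $5/2$. Hence
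\[
 F\le\max_i|t_i(X)|+\tfrac12F+\tfrac52\dist(X,V).
\]
The maximum has $L^2$ norm at most $Cr\sqrt k$, which proves the first bound.

For the second, let $\lambda>\lambda_k(X)$. Since $F\le\|X\|$, Gaussian concentration gives
\[
 e^{-k}\le\PP(F\le\lambda)\le\exp\big(-(\E F-\lambda)_+^2/(2r^2)\big).
\]
So $\E F\le\lambda+r\sqrt{2k}$. The variance of $F$ is at most $r^2$ by the Gaussian Poincar\'e inequality, and the claim follows.
\end{proof}

\end{document}
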